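\documentclass[11pt,a4paper]{article}
\usepackage[hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\eps}{\varepsilon}

\title{Mean-field Evolution of Fermions with Non-integrable Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ fermions on the three-dimensional torus, with Planck constant $\hbar=N^{-1/3}$ and a repulsive pair potential behaving like $|x|^{-s}/N$, without cutoff. For $s>2$ the force is not locally integrable, and the Vlasov field is less regular than the density producing it. We show that the Vlasov equation nevertheless governs the many body dynamics for all $0<s\le s_*$, where $s_*>2$ is an absolute constant. For arbitrary initial states of bounded energy per particle and arbitrary times, the dynamics converges along subsequences to a superposition of weak solutions. Initial data close to a regular Fermi sea follow the corresponding solution in trace norm, with an algebraic rate, as long as it stays regular.
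\end{abstract}

\section{Introduction}

A gas of $N$ fermions in a volume of order one has kinetic energy at least of order $N^{5/3}$. Its mean field regime is therefore also a semiclassical regime, described by
\begin{equation}\label{eq:schr}
i\hbar\partial_t\psi_{N,t}=H_N\psi_{N,t},\qquad
H_N=\sum_j-\frac{\hbar^2}{2}\Delta_j+\frac1N\sum_{i<j}V(x_i-x_j),\qquad \hbar=N^{-1/3}.
\end{equation}
For regular $V$, Benedikter, Porta and Schlein \cite{BPS} proved that semiclassical Slater determinants stay close to Slater determinants under \eqref{eq:schr}. As $N\to\infty$, the phase space density solves the Vlasov equation
\begin{equation}\label{eq:vl}
\partial_tf+p\cdot\nabla_xf+E[f]\cdot\nabla_pf=0,\qquad E[f]=-\nabla V*\rho_f,\qquad \rho_f=\int f\,dp .
\end{equation}
We ask how singular $V$ can be for this description to remain correct. We consider repulsive potentials $V(x)\simeq|x|^{-s}$, so that $s=1$ is the Coulomb case.

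\medskip

There is a natural barrier at $s=2$. For $s<2$ the force is locally integrable. Since the Pauli principle bounds the phase space density, the force exerted at short distances is then small in absolute value. For $s>2$ it is of order $\hbar^{2-s}\gg1$, and it can be negligible only because of cancellations. The same exponent appears in \eqref{eq:vl}, where $E[f]$ has the regularity of $s-2$ derivatives of $\rho_f$.

For classical particles, one expects the mean field description to break down at this barrier. Two particles are deflected by a large angle when they come within distance $N^{-1/s}$, so each particle has about $N^{1-2/s}$ collisions per unit time. For fermions, the de Broglie wavelength $\hbar$ is much larger than $N^{-1/s}$, and the Born approximation gives instead a collision rate of order $\hbar^{5-2s}$. This heuristic count suggests that fermions obey \eqref{eq:vl} in a range of exponents in which classical particles are dominated by collisions.

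\medskip

In this paper we prove that such a range exists. There is an absolute constant $s_*>2$ such that the following holds for $0<s\le s_*$. By Theorem \ref{thm:all}, every sequence of fermionic states with bounded energy per particle has a subsequence whose evolution converges to a superposition of weak solutions of \eqref{eq:vl}. No assumption is made on the initial correlations. By Theorem \ref{thm:sea}, if the initial data approximate a regular Fermi sea with an algebraic rate, then
\[
N^{-1}\tr|\gamma_{N,t}-\omega_{N,t}|\le CN^{-c}.
\]
Here $\gamma_{N,t}$ is the one-particle density and $\omega_{N,t}$ is the projection quantizing the evolved Fermi sea. The main content of these theorems is the case $s>2$. Our value of $s_*-2$ is very small, and we do not reach the exponent $5/2$ suggested by the heuristics.

\medskip

The cancellations come from dispersion. The force at frequency $k$ is a quartic expression in creation and annihilation operators. After a momentum cutoff, we show that its average along the free evolution, over a time slightly longer than $1/k$, is small in \emph{operator norm}. In other words, no state allowed by the Pauli principle can keep the short range force coherent for that long. A corrector transfers this bound to the interacting dynamics and removes all frequencies above a small power of $N$. The remaining frequencies behave classically, and are controlled by a velocity averaging estimate adapted to the Fermi surface.

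\medskip

The Vlasov equation was first derived from \eqref{eq:schr} in \cite{NS,Sp}, and the Hartree and Hartree-Fock approximations in \cite{EESY,BPS}, in all cases for regular potentials. The Coulomb potential was treated in \cite{PRSS} under an assumption on the Hartree-Fock solution. Mixed states with $s<1/2$ were treated in \cite{CLS}, and monokinetic data with Coulomb interaction in \cite{GP}. For classical particles, forces less singular than $1/|x|$ were considered in \cite{HJ} and square integrable forces in \cite{BDJ}. The Coulomb case was recently solved for short times in \cite{HL}. Closest in spirit to our work is \cite{DJ}, where kinetic regularization is used to go slightly beyond square integrable forces.

Several of our tools are borrowed. Velocity averaging goes back to \cite{GLPS,DL}. Kinetic smoothing was used in \cite{CJ,Cb} to solve \eqref{eq:vl} for smooth data and exponents $s>2$. The corrector is a normal form in the sense of \cite{Sh}. Bounding a quartic fermionic operator through anticommutators of cubic ones is an idea found in \cite{HO,Ch}. We also use the modulated energy of \cite{Br,Se,GP}, and we weight excitations by their distance from the Fermi surface, as in \cite{FLLS}.

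\section{Fock space representation and main results}\label{sec:fock}

Let $\T=(\R/2\pi\Z)^3$, with the measure $dx$ normalized to one, and let $e_n(x)=e^{in\cdot x}$ for $n\in\Z^3$. On the fermionic Fock space over $L^2(\T)$ we write $a_n=a(e_n)$ and $a_z=\sum_ne^{in\cdot z}a_n$. The second quantization of $O$ is $d\Gamma(O)$, and $\mathcal N=d\Gamma(1)$. The canonical anticommutation relations imply
\begin{equation}\label{eq:pauli}
\|a(g)\|=\|g\|_2,\qquad \|d\Gamma(O)\|\le\|O\|_{\tr}.
\end{equation}
The interaction is the periodic Riesz potential
\begin{equation}\label{eq:V}
V(x)=\sum_{q\ne0}|q|^{s-3}e^{iq\cdot x}=c_s\int_0^\infty\lambda^{(1-s)/2}(\Theta_\lambda(x)-1)\,d\lambda,\qquad 0<s<3,
\end{equation}
where $\Theta_\lambda$ is the heat kernel and $c_s>0$. It is bounded below and comparable to $|x|^{-s}$ near the origin. On each sector of the Fock space, $H_N$ is defined by \eqref{eq:schr} as a sum of quadratic forms.

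Fix $A>0$. We call a density matrix $\Gamma_N$ \emph{admissible} if it commutes with $\mathcal N$, is supported in $\{\mathcal N\le AN\}$, and satisfies $\tr H_N\Gamma_N\le AN$. We denote its evolution by $\Gamma_{N,t}$ and the one-particle density by $\gamma_{N,t}$, and we write $\langle X\rangle_t=\tr X\Gamma_{N,t}$. By conservation of energy,
\begin{equation}\label{eq:kin}
\tr(1-\hbar^2\Delta)\gamma_{N,t}\le CN\qquad\text{for all }t .
\end{equation}

For a symbol $b(x,p)=\sum_\ell e^{i\ell\cdot x}b_\ell(p)$, we define the Weyl quantization and the associated observable by
\[
\Op(b)e_n=\sum_\ell b_\ell\big(\hbar(n+\ell/2)\big)e_{n+\ell},\qquad \mu(b)=N^{-1}d\Gamma(\Op(b)).
\]
With these conventions, the Pauli principle becomes the constraint $0\le f\le1$.

\begin{thm}\label{thm:all}
There is an absolute constant $s_*>2$ such that the following holds for $0<s\le s_*$. Let $\Gamma_N$ be any sequence of admissible states and let $T>0$. Then there are a subsequence and a probability measure $\mathbb P$ on weakly-$*$ continuous curves $f:[0,T]\to L^\infty(\T\times\R^3)$ such that
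\[
\langle\mu(b_1)\cdots\mu(b_n)\rangle_t\to\int d\mathbb P(f)\prod_{i=1}^n\int b_if_t\,dxdp
\]
for all $t\in[0,T]$, $n\ge1$ and $b_i\in C_c^\infty(\T\times\R^3)$. The $\mathbb P$-expectation of $\int(1+|p|^2)f_t$ is bounded in $t$. Almost every $f$ satisfies $0\le f\le1$ and $E[f]\in L^1([0,T];L^{3/2}(\T))$, and solves \eqref{eq:vl} in the sense of distributions.
\end{thm}

At zero temperature we can identify the limit and obtain strong convergence. We call $f=\mathbf 1_{\{h<0\}}$ a \emph{regular Fermi sea} on $[0,T]$ if $h\in C^\infty([0,T]\times\T\times\R^3)$ is real and has the following properties.
\begin{itemize}
\item[(a)] There is $P\ge1$ such that $h=1$ for $|p|\ge P$.
\item[(b)] $\partial_th+p\cdot\nabla_xh+E[f]\cdot\nabla_ph=0$.
\item[(c)] At every point of $\{h=0\}$ we have $\nabla_ph\ne0$, and the second fundamental form of the Fermi surface $\{p:h(t,x,p)=0\}$ is not zero.
\end{itemize}
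Then $\rho_f$ and $\Phi=V*\rho_f$ are smooth, $f$ solves \eqref{eq:vl}, and the energy $\mathcal E(f)=\frac12\int|p|^2f+\frac12\int\Phi\rho_f$ is conserved.

\begin{thm}\label{thm:sea}
Let $0<s\le s_*$, let $f$ be a regular Fermi sea on $[0,T]$, and let $\omega_{N,t}=\mathbf 1(\Op(h_t)<0)$. For an admissible state $\Gamma_N$, set
\[
\eps_N=N^{-1}\tr|\gamma_{N,0}-\omega_{N,0}|+\big(N^{-1}\tr H_N\Gamma_N-\mathcal E(f)\big)_+ .
\]
Then, with an absolute constant $c>0$ and a constant $C=C(s,A,T,h)$,
\begin{equation}\label{eq:main}
\sup_{0\le t\le T}N^{-1}\tr|\gamma_{N,t}-\omega_{N,t}|\le C(\eps_N+N^{-c})^{1/4}.
\end{equation}
\end{thm}

{\it Remarks.}
\begin{itemize}
\item In a Slater determinant, the variance of $\mu(b)$ is $O(N^{-1})$. Hence, if the $\Gamma_N$ are Slater determinants and $\langle\mu(b)\rangle_0\to\int bf_0$ for all $b$, then $\mathbb P$-almost every solution in Theorem \ref{thm:all} starts at $f_0$. We do not claim that weak solutions are unique.
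\item Neither theorem assumes the commutator bounds of \cite{BPS}. The Slater determinant associated with the projection $\Pi_0$ of Section \ref{sec:proof} is an example with $\eps_N$ bounded by a negative power of $N$.
\item Suppose that the initial Fermi surfaces are analytic in $(x,p)$, surround the origin and are positively curved. Then a regular Fermi sea exists for a positive time, by the abstract Cauchy-Kovalevskaya theorem \cite{Ni} applied to their radial function. We do not use this fact in the proofs.
\item The conclusion \eqref{eq:main} is weaker than that of \cite{BPS} for regular potentials. The rate is not optimal, and $\omega_{N,t}$ is built from the Vlasov solution rather than from the Hartree-Fock solution.
\end{itemize}

Throughout, $s\le2+\alpha$ with $0<\alpha\le1/4$. The value of $\alpha=s_*-2$ is fixed in \eqref{eq:par}. Constants hidden in $\lesssim$ may depend on $\alpha,s,A,T,h$ and on the number $n$ of observables. \emph{Exponents} denoted by $C$ or $c$ are absolute and, before \eqref{eq:par}, independent of $\alpha$. Exponents $C_n$ depend only on $n$. We fix a smooth radial function $0\le\chi\le1$ with $\chi(p)=1$ for $|p|\le1$ and $\chi(p)=0$ for $|p|\ge2$.

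\section{Bounds on the high frequency interaction}\label{sec:high}

We decompose $V=\sum_{k=1,2,4,\dots}V_k$, where $\widehat V_k(q)=\varphi(q/k)|q|^{s-3}$ and $\varphi$ is smooth, radial and supported in $\{1/2\le|q|\le2\}$. Then
\begin{equation}\label{eq:Vk}
|\nabla^jV_k(x)|\lesssim k^{s+j}(1+k|x|)^{-20}.
\end{equation}
Let $\cL_0$ be $i/\hbar$ times the commutator with the kinetic energy. Let $\cL_k$ be $i/\hbar$ times the commutator with $N^{-1}\sum_{i<j}V_k(x_i-x_j)$, and let $\cL=\sum_{k\ge1}\cL_k$. Polynomials in finitely many $a_n,a_n^*$ preserve the form domain of $H_N$, and $\sum_k|V_k|\lesssim|x|^{-s}$. For such polynomials, dominated convergence gives
\begin{equation}\label{eq:heis}
\tfrac{d}{dt}\langle X\rangle_t=\langle(\partial_t+\cL_0+\cL)X\rangle_t .
\end{equation}
Directly from the definitions,
\begin{equation}\label{eq:comm}
\cL_0\mu(b)=\mu(p\cdot\nabla_xb),\qquad
\cL_kd\Gamma(O)=\frac{i}{\hbar N}\int dz\;a_z^*\,d\Gamma\big([V_k(\cdot-z),O]\big)\,a_z .
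\end{equation}

We say that a symbol $b(t,x,p)$ has \emph{size} $\Lambda\ge1$ if it vanishes for $|p|>\Lambda$ and its derivatives up to order $m$ are bounded by $\Lambda$. Here $m$ is a large integer depending only on $n$. We call $b$ \emph{elementary} if, in addition, $b=e^{i\ell\cdot x}\beta(t,p)$ with $|\ell|\le\Lambda$. Our estimates are multilinear in the symbols and polynomial in $\Lambda$. By Fourier expansion, it is therefore enough to prove them for elementary symbols, at the price of increasing $m$.

The main result of this section shows that high frequencies do not affect slowly varying observables.

\begin{thm}\label{thm:high}
There is an absolute constant $c_0\in(0,1]$ such that, for every admissible state and every $X=\mu(b_1)\cdots\mu(b_n)$ with symbols of size $\Lambda$,
\[
\Big|\int_0^t\langle\cL_kX\rangle_{t'}\,dt'\Big|\lesssim\Lambda^{C_n}\hbar^{-3\alpha}k^{-c_0}\qquad\text{for all }k\ge1,\ t\in[0,T].
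\]
\end{thm}

We start with a bound at fixed time. For $r\ge1$, we define
\[
\psi_y=N^{-1/2}a(u_y),\qquad u_y=\sum_n\chi(\hbar n/r)e^{-in\cdot y}e_n .
\]
Then $\|\psi_y\|\lesssim r^{3/2}$ and $|u_y(x)|\lesssim Nr^3(1+|x-y|/\hbar)^{-10}$. If $b$ is elementary with $\beta(p)=\int\check\beta(\xi)e^{i\xi\cdot p}d\xi$, and if $r\ge2\Lambda$, then
\begin{equation}\label{eq:rep}
\mu(b)=\int d\xi\,\check\beta(\xi)\int dy\,e^{i\ell\cdot y}\,\psi^*_{y-\hbar\xi/2}\psi_{y+\hbar\xi/2}.
\end{equation}
An operator is called \emph{$r$-limited} if it is an even polynomial in the $a_n,a_n^*$ with $\hbar|n|\le2r$. We write $\cL_k^R$ for the expression \eqref{eq:comm} in which $a_z$ is replaced by $\sum_n\chi(\hbar n/R)e^{in\cdot z}a_n$, and $a_z^*$ by its adjoint.

\begin{lem}\label{lm:static}
Let $Y_y,Y_y'$ be $r$-limited with norm at most one, let $J_y=\psi_y^*\psi_{y+\hbar\xi}$, and let $R\ge2r$. Then
\begin{align}
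\int dy\,|\langle Y_y\,\cL_k(J_y)\,Y_y'\rangle_t|&\lesssim r^C(1+|\xi|)^5\,k^\alpha(1+\hbar k)^{-1/2},\label{eq:st1}\\
\int dy\,|\langle Y_y\,(\cL_k-\cL_k^R)(J_y)\,Y_y'\rangle_t|&\lesssim r^C(1+|\xi|)^5\,k^\alpha(1+\hbar k)^{1/2}R^{-1}.\label{eq:st2}
\end{align}
The sum over $k$ of the right side of \eqref{eq:st1} is $\lesssim r^C(1+|\xi|)^5\hbar^{-\alpha}$.
\end{lem}

\begin{proof}
We have $J_y=d\Gamma(O_y)$ with $O_y=N^{-1}|u_y\rangle\langle u_{y+\hbar\xi}|$. Let $w(y-z)=\hbar^{-1}\|[V_k(\cdot-z),O_y]\|_{\tr}$. If $\hbar k\le1$, we subtract the constant $V_k(y-z)$ inside the commutator. Then \eqref{eq:Vk} gives
\[
w(y)\lesssim r^C(1+|\xi|)^5k^{s+1}(1+k|y|)^{-4}.
\]
If $\hbar k>1$, we bound the two terms of the commutator separately, using
\[
\|V_k(\cdot-z)u_y\|_2\lesssim k^{s-3/2}Nr^3(1+|y-z|/\hbar)^{-4}.
\]
In both cases,
\begin{equation}\label{eq:w}
\|w\|_1\lesssim r^C(1+|\xi|)^5k^{s-2}(1+\hbar k)^{1/2}.
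\end{equation}

Let $\Psi=\Gamma_{N,t}^{1/2}$, with the Hilbert-Schmidt norm. By \eqref{eq:pauli} and \eqref{eq:comm}, the left side of \eqref{eq:st1} is at most
\begin{equation}\label{eq:form}
N^{-1}\int dydz\,w(y-z)\,\|a_zY_y^*\Psi\|\,\|a_zY'_y\Psi\| .
\end{equation}
Let $a_z^{>Q}$ be the part of $a_z$ with $\hbar|n|>Q$. For $Q\ge2r$ it commutes with $Y_y^*$ and $Y_y'$. Hence, using also \eqref{eq:kin},
\[
\|a_zY'_y\Psi\|\lesssim(Nr^3)^{1/2}+\|a_z^{>2r}\Psi\|,\qquad \int dz\,\|a_z^{>Q}\Psi\|^2\lesssim NQ^{-2},
\]
and the same holds with $Y_y^*$, or with bounded momentum multipliers inserted in $a_z$. So \eqref{eq:form} is $\lesssim r^3\|w\|_1$. We gain a factor $Q^{-1}$ whenever one of the two fields $a_z^*,a_z$ involves only momenta above $Q\ge2r$. With $Q=R$, this proves \eqref{eq:st2}.

If $\hbar k<16r$, \eqref{eq:st1} follows from \eqref{eq:w}. Otherwise we take $Q=\hbar k/8$. Since $V_k$ has only frequencies $|q|\ge k/2$, the term of \eqref{eq:comm} in which both fields have momenta below $Q$ vanishes after integration over $z$. We therefore gain $(\hbar k)^{-1}$, and \eqref{eq:st1} follows.
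\end{proof}

Next we consider quartic operators. Fix $R\ge1$, $k$ and $\ell\in\Z^3$, with $\hbar k\le R$ and $|\ell|\le\min(k,R)$. For a function $g(\kappa,p,p')$ supported in $\{|\kappa|\le3,\ |p|,|p'|\le5R\}$, let
\[
Q[g]=N^{-2}\sum_{q,n,n'}g(q/k,p,p')\,a^*_{n+q+\ell}\,a^*_{n'-q}\,a_{n'}a_n,\qquad
p=\hbar\big(n+\tfrac{q+\ell}2\big),\quad p'=\hbar\big(n'-\tfrac q2\big).
\]
We call the four operators, from left to right, legs $1$ to $4$. Write $g=\int\check g\,e^{i(v\cdot\kappa+\xi\cdot p+\xi'\cdot p')}dv\,d\xi\,d\xi'$, and set $\|g\|_{(j)}=\int|\check g|(1+|\xi|)^j(1+|\xi'|)^j$. With $r=10R$ and $y'=y+v/k$, we have
\begin{equation}\label{eq:repQ}
Q[g]=\int dv\,d\xi\,d\xi'\,\check g\int dy\,e^{i\ell\cdot y}\,\psi^*_{y-\hbar\xi/2}\psi^*_{y'-\hbar\xi'/2}\psi_{y'+\hbar\xi'/2}\psi_{y+\hbar\xi/2}.
\end{equation}
It follows that, for $10R$-limited $Y,Y'$,
\begin{equation}\label{eq:Qbd}
\|Q[g]\|\lesssim R^6\|g\|_{(0)},\qquad |\langle Y\cL(Q[g])Y'\rangle_t|\lesssim\hbar^{-\alpha}R^C\|g\|_{(5)}\|Y\|\|Y'\| .
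\end{equation}
For the second bound, write the monomial in \eqref{eq:repQ} as
\[
\psi_1^*\psi_2^*\psi_3\psi_4=(\psi_1^*\psi_4)(\psi_2^*\psi_3)-\{\psi_4,\psi_2^*\}\,\psi_1^*\psi_3,
\]
and apply the Leibniz rule and Lemma \ref{lm:static}. If $d$ is the distance between the points of $\psi_4$ and $\psi_2$, the anticommutator is a number of size at most $CR^3(1+d/\hbar)^{-10}$. This compensates for the distance between the points of $\psi_1$ and $\psi_3$, which is at most $d+\hbar|\xi|+\hbar|\xi'|$.

The free evolution acts on these operators by
\begin{equation}\label{eq:free}
e^{\tau\cL_0}Q[g]=Q[e^{i\tau\Omega}g],\qquad \Omega=k\kappa\cdot(p-p')+\ell\cdot p .
\end{equation}
The next lemma contains the cancellation on which the paper rests.

\begin{lem}\label{lm:avg}
Let $g$ be odd in $\kappa$ and supported in $\{1/2\le|\kappa|\le2,\ |p|,|p'|\le2R\}$, with derivatives up to order $20$ bounded by one. Assume $2\le R\le M\le k^{1/10}$ and $k\le\hbar^{-2}$. Set $\theta=M/k$ and $\overline Q=\theta^{-1}\int_0^\theta e^{\tau\cL_0}Q[g]\,d\tau$.
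\begin{itemize}
\item[(i)] If $\hbar k\le1/M$, then $\|\overline Q\|\lesssim R^CM^{-1/2}$.
\item[(ii)] If $\hbar k\ge\delta$ with $1/M\le\delta\le1/2$, then $\|\overline Q\|\lesssim R^C(\delta+\delta^{-13}M^{-1/4})$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $k$ is large, since otherwise \eqref{eq:Qbd} suffices.

\emph{Step 1: Proof of (i).} We have $\overline Q=Q[g\,\nu(\theta\Omega)]$, where $\nu(x)=\int_0^1e^{iux}du$. All derivatives of $\nu$ are $O((1+|x|)^{-1})$. We use the identity
\[
a^*_{n+q+\ell}a^*_{n'-q}a_{n'}a_n=(a^*_{n+q+\ell}a_n)(a^*_{n'-q}a_{n'})-\delta_{n,n'-q}\,a^*_{n+q+\ell}a_{n'} .
\]
By \eqref{eq:pauli}, the last term contributes at most $C(\hbar k)^3R^3\lesssim R^3M^{-3}$.

In the first term we insert partitions of unity $\sum_{j\in\Z^3}\zeta(Mp-j)=1$ in $p$ and $p'$, with $\zeta\in C_c^\infty$. Only indices $|j|,|j'|\lesssim MR$ occur. On the piece labelled by $(j,j')$ we have $\theta\Omega=\kappa\cdot(j-j')+O(1)$. Legs $1$ and $4$ then have momenta in a ball $B_j$ of radius $C/M$, and legs $2$ and $3$ in the ball $B_{j'}$. Taking the Fourier transform of each piece in $(Mp,Mp')$, we write the first term as
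\[
\int d\eta\,d\eta'\sum_{q,j,j'}G_{jj'}(q,\eta,\eta')\,X^\eta_{j,q+\ell}X^{\eta'}_{j',-q},\qquad
X^\eta_{j,q}=\frac1N\sum_{\hbar n,\,\hbar(n+q)\in B_j}e^{iM\hbar\,\eta\cdot(n+q/2)}a^*_{n+q}a_n .
\]
The coefficients vanish unless $1/2\le|q|/k\le2$, and
\[
|G_{jj'}|\lesssim\big(1+|q\cdot(j-j')|/k\big)^{-1}(1+|\eta|)^{-4}(1+|\eta'|)^{-4}.
\]
By Schur's test, the matrix $(G_{jj'})$ has norm $\lesssim(MR)^2\log(MR)\,(1+|\eta|)^{-4}(1+|\eta'|)^{-4}$.

The operators $X_{j,q}^\eta$ are the Fourier coefficients, in $y$, of a product of two translates of the field $N^{-1/2}\sum_{\hbar n\in B_j}e^{in\cdot y}a_n$ and its adjoint. This field has norm $\lesssim M^{-3/2}$. By Parseval's identity,
\[
\sum_q\big(X^{\eta*}_{j,q}X^\eta_{j,q}+X^\eta_{j,q}X^{\eta*}_{j,q}\big)\lesssim M^{-6}.
\]
The Cauchy-Schwarz inequality bounds the first term by $(MR)^2\log(MR)\,(MR)^3M^{-6}$, which proves (i).

\emph{Step 2: The exchange region.} We turn to (ii). Terms with $p\simeq p'$ do not oscillate, but they nearly cancel. With $\chi_\delta=\chi((p-p')/\delta)$ and $\bar p=(p+p')/2$, we split $g=g_0+g_1+g_2$, where
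\[
g_0=g(\kappa,\bar p,\bar p)\chi_\delta,\qquad g_1=\big(g-g(\kappa,\bar p,\bar p)\big)\chi_\delta,\qquad g_2=g(1-\chi_\delta).
\]
The factors $\chi_\delta$ and $(p-p')\chi_\delta$ are Fourier transforms of measures of mass $O(1)$ and $O(\delta)$. Hence $\|g_1\|_{(0)}\lesssim R^C\delta$ and $\|g_2\|_{(0)}\lesssim R^C$.

Exchanging legs $1\leftrightarrow2$ and $3\leftrightarrow4$ shows that $Q[g_0]=Q[g_0(-\kappa-\ell/k,p',p)]$. Since $g_0$ is odd in $\kappa$ and symmetric in $(p,p')$, we obtain
\[
2Q[g_0]=Q[g_0(\kappa,p,p')-g_0(\kappa+\ell/k,p,p')].
\]
By \eqref{eq:Qbd}, $\|Q[g_0]\|+\|Q[g_1]\|\lesssim R^C(\delta+|\ell|/k)\lesssim R^C\delta$. Averaging over $\tau$ does not increase these norms.

\emph{Step 3: The dispersive region.} On the support of $g_2$ we have $|p-p'|\ge\delta$ and $\hbar|q|\ge\delta/2$. Since $\hbar|\ell|\ll\delta$, the momentum of leg $1$ is at distance at least $\delta/4$ from those of legs $3$ and $4$. We partition the momentum of each leg into cubes of side $\delta/100$, keep the quadruples of cubes meeting this support, and apply the Fourier representation \eqref{eq:repQ} to each. This writes $Q[g_2]$ as a superposition, of total weight $\lesssim R^C\delta^{-12}$, of operators
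\[
O=\int dy\,e^{i\ell\cdot y}a^*(\phi^1_y)a^*(\phi^2_y)a(\phi^3_y)a(\phi^4_y),\qquad
\phi^i_y=N^{-1/2}\sum_{\hbar n\in\cC_i}e^{-in\cdot(y+y_i)}e_n .
\]
Here $\|\phi_y^i\|_2\le1$, and the cube $\cC_1$ is at distance at least $\delta/8$ from $\cC_3\cup\cC_4$.

Write $\mathbf y=(y,\tau)$, with the probability measure $d\mathbf y=dy\,d\tau/\theta$ on $\T\times[0,\theta]$, and let $\phi^i_{\mathbf y}=e^{-i\tau\hbar\Delta/2}\phi_y^i$. The time average of $O$ is
\[
\overline O=\int d\mathbf y\,a^*(\phi^1_{\mathbf y})Z_{\mathbf y}=\sum_{\hbar n\in\cC_1}a_n^*\,\Xi_n,\qquad
\Xi_n=\int d\mathbf y\,\langle e_n,\phi^1_{\mathbf y}\rangle Z_{\mathbf y},
\]
where $Z_{\mathbf y}=e^{i\ell\cdot y}a^*(\phi^2_{\mathbf y})a(\phi^3_{\mathbf y})a(\phi^4_{\mathbf y})$. The sum has at most $N$ terms, and $\Xi_n^*\Xi_n\le\{\Xi_n^*,\Xi_n\}$. Therefore
\begin{equation}\label{eq:sos}
\|\overline O\|^2\le N\,\Big\|\int d\mathbf y\,d\mathbf y'\,\langle\phi^1_{\mathbf y},\phi^1_{\mathbf y'}\rangle\,\{Z^*_{\mathbf y},Z_{\mathbf y'}\}\Big\| .
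\end{equation}
We move all operators depending on $\mathbf y$ to the left of those depending on $\mathbf y'$. Since $Z$ is cubic, the terms without contractions cancel. Each remaining term is a product $Y_{\mathbf y}Y'_{\mathbf y'}$ of operators of norm at most one, multiplied by one or more contractions. The possible contractions are $\langle\phi^2_{\mathbf y},\phi^2_{\mathbf y'}\rangle$ and $\langle\phi^j_{\mathbf y'},\phi^i_{\mathbf y}\rangle$ with $i,j\in\{3,4\}$.

The norm of $\int\mathcal K(\mathbf y,\mathbf y')Y_{\mathbf y}Y'_{\mathbf y'}$ is at most the norm of $\mathcal K$ as an operator on $L^2(d\mathbf y)$. Multiplying a kernel by an inner product of vectors of norm at most one does not increase this operator norm. It is thus enough to consider the kernel given by $\langle\phi^1_{\mathbf y},\phi^1_{\mathbf y'}\rangle$ times a single contraction.

This kernel is a convolution in $y$. At the Fourier mode $n_0$, it reduces to
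\[
N^{-2}\sum_{n\pm n'=n_0}d_n\,e^{-i(\tau-\tau')\lambda_n},\qquad |d_n|\le1,\qquad \lambda_n=\tfrac\hbar2(|n|^2\pm|n'|^2).
\]
Here $\hbar n\in\cC_1$, and $\hbar n'$ lies in $\cC_2$ for the upper sign and in $\cC_3\cup\cC_4$ for the lower sign. By the standard Bessel inequality for exponentials, its norm on $L^2(d\tau/\theta)$ is $\lesssim N^{-2}$ times the maximal number of $\lambda_n$ in an interval of length $1/\theta$.

Note that $\hbar/\theta\le R/M$. For the upper sign, the points $\hbar n$ to be counted lie in a spherical shell of thickness $\lesssim(R/M)^{1/2}$. For the lower sign we have $\hbar|n_0|\ge\delta/8$, so they lie in a slab of thickness $\lesssim R/(M\delta)$. In both cases they also lie in $\cC_1$, so their number is $\lesssim N\delta^{-1}(R/M)^{1/2}$. Inserting this in \eqref{eq:sos} gives $\|\overline O\|\lesssim\delta^{-1/2}(R/M)^{1/4}$, and (ii) follows.
\end{proof}

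\begin{proof}[Proof of Theorem \ref{thm:high}]
By the Leibniz rule, it is enough to estimate $\int_0^t\langle Y\cL_k(\mu(b))Y'\rangle$, where $b=e^{i\ell\cdot x}\beta$ is elementary and $Y,Y'$ are products of the other factors. Let $R=k^\eps$, with a small absolute constant $\eps$ to be chosen. If $\hbar k>R^{1/2}$, then \eqref{eq:rep} and \eqref{eq:st1} give the bound $\Lambda^{C_n}\hbar^{-\alpha}R^{-1/8}$. They also give the claim if $\Lambda>R/4$. We may therefore assume $\hbar k\le R^{1/2}$ and $\Lambda\le R/4$. In particular $k\le\hbar^{-2}$.

By \eqref{eq:st2} with $r=2\Lambda$, replacing $\cL_k$ with $\cL_k^R$ costs $\Lambda^{C_n}k^\alpha R^{-3/4}$. From \eqref{eq:comm} we compute $\cL_k^R\mu(b)=Q[g]$, where, with $q=k\kappa$,
\begin{equation}\label{eq:g}
g=\widehat V_k(q)\,\frac{i}{\hbar}\big[\beta(p-\tfrac{\hbar q}2)-\beta(p+\tfrac{\hbar q}2)\big]\,\chi\Big(\frac{p'+\hbar q/2}{R}\Big)\chi\Big(\frac{p'-\hbar q/2}{R}\Big).
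\end{equation}
Up to a factor $Ck^\alpha R^C$, this function satisfies the assumptions of Lemma \ref{lm:avg}, and so does $\partial_tg$.

Let $M_1=R^{C_1}$ and $M_2=R^{C_2}$. If $\hbar k\le1/M_1$, we apply part (i) with $M=M_1$. Otherwise we apply part (ii) with $\delta=1/M_1$ and $M=M_2$. We choose $C_1$ large, then $C_2$ large, and finally $\eps$ small. In both cases we obtain $\|\overline Q\|\lesssim k^\alpha R^{-1}$.

We now introduce the corrector
\[
B=\int_0^\theta(1-\tau/\theta)\,e^{\tau\cL_0}Q[g]\,d\tau,\qquad\text{which satisfies}\qquad \cL_0B=\overline Q-Q[g].
\]
By \eqref{eq:free}, $B=Q[\tilde g]$ with $\|\tilde g\|_{(5)}+\|\partial_t\tilde g\|_{(5)}\lesssim\theta k^\alpha(RM)^C$. Equation \eqref{eq:heis} gives
\[
\langle YQ[g]Y'\rangle_t=\langle Y\overline QY'\rangle_t-\tfrac d{dt}\langle YBY'\rangle_t+\langle Y\,((\partial_t+\cL)B)\,Y'\rangle_t+\langle\dot YBY'+YB\dot Y'\rangle_t,
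\]
where $\dot Y=(\partial_t+\cL_0+\cL)Y$. We integrate in time. We use \eqref{eq:Qbd} for the second and third terms, and Lemma \ref{lm:static} with $r=10R$ for the last one. This gives
\[
\Big|\int_0^t\langle YQ[g]Y'\rangle\Big|\lesssim\Lambda^{C_n}k^\alpha\big(R^{-1}+\hbar^{-\alpha}(RM)^Ck^{-1}\big).
\]
If $\eps$ is small enough, then $(RM)^C\le k^{1/2}$. Since $k^\alpha\le\hbar^{-2\alpha}$, the theorem follows with $c_0=\eps/8$.
\end{proof}

\section{Proof of main results}\label{sec:proof}

We first replace the quantum state with a random phase space density. Let $L=\lceil\hbar^{-1/2}\rceil$ and partition $\Z^3$ into cubes $\mathcal Q$ of side $L$. The functions
\[
w_{\mathcal Q,y}=L^{-3/2}\sum_{n\in\mathcal Q}e^{-in\cdot y}e_n,\qquad y\in(2\pi L^{-1}\Z/2\pi\Z)^3,
\]
form an orthonormal basis. To the index $\iota=(\mathcal Q,y)$ we attach the cell
\[
\big(y+[0,2\pi/L)^3\big)\times\hbar\big(\mathcal Q+[0,1)^3\big),
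\]
and a point $z_\iota$ in it. These cells have volume $1/N$ and diameter $O(\hbar^{1/2})$, and they tile $\T\times\R^3$.

The occupation numbers $a^*(w_\iota)a(w_\iota)$ commute. Let $F$ be the function equal, on each cell, to the corresponding occupation number. We regard $F$ as a random function with values in $\{0,1\}$, and denote by $\E_t$ the expectation in the state $\Gamma_{N,t}$. Then $\int F\le A$. Also, $\E_t\int w(p)F=\langle\mu(w)\rangle_t+O(\hbar^{1/2})$ whenever $|\nabla w|\lesssim1+|p|$. In particular $\E_t\int|p|^2F\lesssim1$.

Let $D(b)=\sum_\iota b(z_\iota)|w_\iota\rangle\langle w_\iota|$. For $b$ of size $\Lambda$, we have
\begin{equation}\label{eq:wan}
\|\Op(b)-D(b)\|_{\tr}\lesssim N\Lambda^C\hbar^{1/2},\qquad \Big\|\mu(b)-\int bF\Big\|\lesssim\Lambda^C\hbar^{1/2}.
\end{equation}
Indeed, the $w_{\mathcal Q,y}$ are eigenvectors, with eigenvalues $e^{i\ell\cdot y}$, of the cyclic shift by $\ell$ within $\mathcal Q$. This shift agrees with multiplication by $e^{i\ell\cdot x}$ on all but a fraction $O(|\ell|/L)$ of the $e_n$, $n\in\mathcal Q$. Moreover, $b$ varies by $O(\Lambda\hbar^{1/2})$ on each cell. This gives the first bound, and the second follows from \eqref{eq:pauli}.

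Let $E_K[F]=-\sum_{k\le K}\nabla V_k*\rho_F$. We define a derivation $\cD_K$ on polynomials in $F$ by
\[
\cD_K\int bF=\int\big(p\cdot\nabla_xb+E_K[F]\cdot\nabla_pb\big)F .
\]

\begin{prp}\label{prp:vl}
After decreasing $c_0$, the following holds. For $K\ge1$ and $X=\prod_{i=1}^n\int b_iF$, with symbols of size $\Lambda$,
\begin{equation}\label{eq:approx}
\Big|\E_tX-\E_0X-\int_0^t\E_{t'}(\partial_{t'}+\cD_K)X\,dt'\Big|\lesssim\Lambda^{C_n}\big(\hbar^{-3\alpha}K^{-c_0}+K^C\hbar^{c_0}\big).
\end{equation}
For $X=\int\Phi F$, with a fixed smooth function $\Phi(t,x)$, the left side is $O(\hbar^{c_0})$.
\end{prp}

\begin{proof}
We apply \eqref{eq:heis} to $\prod_i\mu(b_i)$. The frequencies $k>K$ are removed by Theorem \ref{thm:high}. Let $R$ be a small power of $\hbar^{-1}$. The claim is trivial unless $K,4\Lambda\le R$. For $k\le K$, we replace $\cL_k$ with $\cL_k^R$ by \eqref{eq:st2}.

In \eqref{eq:g} we then replace the difference quotient with $-iq\cdot\nabla\beta$ and the cutoffs with $\chi(p'/R)^2$. We drop the normal ordering and apply \eqref{eq:wan} to every factor. These steps cost $\Lambda^{C_n}(KR)^C\hbar^{1/2}$. We are left with $\cD_K$, except that $\rho_F$ is replaced by $\int\chi(p/R)^2F\,dp$. Removing this cutoff costs $\Lambda^{C_n}K^C/R$, because $\E_t\int|p|^2F\lesssim1$. This proves \eqref{eq:approx}.

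The operator $\mu(\Phi)$ commutes with the interaction, so $\frac d{dt}\langle\mu(\Phi)\rangle_t=\langle\mu(\partial_t\Phi+p\cdot\nabla\Phi)\rangle_t$. We cut these symbols at $|p|\simeq R$, with error $O(R^{-1})$ by \eqref{eq:kin}, and use \eqref{eq:wan} again.
\end{proof}

We now fix the parameters. With a small absolute constant $\sigma>0$, specified in Section \ref{sec:reg}, we set
\begin{equation}\label{eq:par}
K_3=\hbar^{-\sigma},\qquad K_2=K_3^\sigma,\qquad K_1=K_2^\sigma,\qquad \alpha=\min(10^{-5},\sigma^3/600),\qquad s_*=2+\alpha .
\end{equation}
Thus $\hbar^{-3\alpha}\le K_1^{1/200}$. For fixed symbols and $K=K_2$, the error in \eqref{eq:approx} is $O(\hbar^c)$.

Let $f$ be a regular Fermi sea. We allow the trivial case $h\equiv1$, $f=0$, $P=1$. We measure the difference $u=F-f$ by
\[
\cH=\int|h|\,|u|+\int_{|p|\ge P}|p|^2F .
\]
Since $\nabla_ph\ne0$ on the Fermi surface, the set $\{p:|p|\le2P,\ |h|\le\lambda\}$ has measure $\lesssim\lambda$. Since $|u|\le1$, optimizing over $\lambda$ gives
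\begin{equation}\label{eq:coer}
\int dx\,\Big(\int_{|p|\le2P}|u|\,dp\Big)^2\lesssim\cH .
\end{equation}
We decompose $\rho_u=\sum_{R=0,1,2,4,\dots}\rho^R$, where $\rho^R=\int\beta_Ru\,dp$ and
\[
\beta_0=\chi(p/P),\qquad \beta_R=\chi(p/2RP)-\chi(p/RP)\quad(R\ge1).
\]
Let $m_k=k^{-\alpha}\nabla V_k$, so that $\|m_k\|_1\lesssim1$. We define
\begin{equation}\label{eq:Y}
\cY=\sum_{k\le K_2}k^{3\alpha}\Big(\|m_k*\rho^0\|_2^2+\sum_{R\ge1}R^{1/4}\|m_k*\rho^R\|_{3/2}^{3/2}\Big).
\end{equation}
Let $E^0$ be the contribution of $\rho^0$ to $E_{K_2}[u]$, and $E^1$ the contribution of all the other $\rho^R$. By H\"older's inequality,
\begin{equation}\label{eq:E01}
E_{K_2}[u]=E^0+E^1,\qquad \|E^0\|_2^2+\|E^1\|_{3/2}^{3/2}\lesssim\cY .
\end{equation}
At a fixed time, $\cY$ is not controlled by $\cH$, because of the factor $k^{3\alpha}$. The next proposition recovers this loss after integration in time. Its proof is postponed to Section \ref{sec:reg}.

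\begin{prp}\label{prp:reg}
For every $\eta>0$ there is $C_\eta$ such that, for every admissible state and all $t\in[0,T]$,
\[
\int_0^t\E_{t'}\cY\,dt'\le C_\eta\int_0^t\E_{t'}\cH\,dt'+\eta\,(\E_0\cH+\E_t\cH)+C_\eta\hbar^c .
\]
\end{prp}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We take $h\equiv1$. Then $\E_t\cH\lesssim1$, and Proposition \ref{prp:reg} gives $\int_0^T\E_t\cY\,dt\lesssim1$. By \eqref{eq:Y},
\begin{equation}\label{eq:tail}
\int_0^T\E_t\|\nabla V_k*\rho_F\|_{3/2}\,dt\lesssim k^{-\alpha/2}\qquad(k\le K_2).
\end{equation}
Let $\mathcal X=\{f:0\le f\le1\}$, which is compact and metrizable in the weak-$*$ topology. Let $\pi^N_t$ be the law of $F$ on $\mathcal X$. Fix $X=\prod_i\int b_if$ with $b_i\in C_c^\infty$. By \eqref{eq:approx} with cutoff $K_2$, and by \eqref{eq:tail}, we have for every fixed $K$
\begin{equation}\label{eq:lim}
\pi_t^N(X)-\pi_0^N(X)=\int_0^t\pi_{t'}^N(\cD_KX)\,dt'+O(K^{-\alpha/2})+O(\hbar^c).
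\end{equation}
The integrand is bounded uniformly in $N$, so the functions $t\mapsto\pi^N_t(X)$ are asymptotically equicontinuous. By the Arzel\`a-Ascoli and Stone-Weierstrass theorems, a subsequence converges for every $t$ to a weakly continuous family of probability measures $\pi_t$. The bound on the expectation of $\int(1+|p|^2)f$ passes to the limit by lower semicontinuity.

For fixed $k$, the map $f\mapsto\nabla V_k*\rho_f$ becomes continuous after inserting a cutoff $\chi(p/R)$. The cutoff produces an error $O(R^{-2})$ in expectation, uniformly in $N$. Hence \eqref{eq:tail} and \eqref{eq:lim} hold for $\pi_t$, the former for all $k$. In particular, $E[f]=-\sum_k\nabla V_k*\rho_f$ converges in $L^1(\pi_t\,dt;L^{3/2})$. Letting $K\to\infty$, we find that $\pi_t$ solves the continuity equation associated with \eqref{eq:vl}.

We embed $\mathcal X$ in $\R^\infty$ through the coordinates $\int b_if$, for a countable family of symbols which is dense in $C^1_c$. The superposition principle \cite[Theorem 7.1]{AT} states the following. Suppose that a weakly continuous family of probability measures on $\R^\infty$ solves a continuity equation, tested on smooth cylinder functions, and that each component of the Borel vector field is integrable in space and time. Then the family consists of the time marginals of a probability measure on integral curves of that vector field.

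This applies here. The coordinates are bounded, so cylinder functions can be approximated in $C^1$ by polynomials. The resulting measure is $\mathbb P$, and the convergence of the observables follows from \eqref{eq:wan}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sea}]
\emph{Step 1: Reduction to $\cH$.} Let $\Pi_t$ be the projection onto the span of the $w_\iota$ with $h_t(z_\iota)<0$. For $0\le\gamma\le1$ with $\tr\gamma\lesssim N$, set
\[
d(\gamma)=N^{-1}\tr D(h_t)(\gamma-\Pi_t)=N^{-1}\sum_\iota|h_t(z_\iota)|\,|\gamma_{\iota\iota}-(\Pi_t)_{\iota\iota}| .
\]
For small $\lambda$, at most $CN(\lambda+\hbar^{1/2})$ cells have $|h_t(z_\iota)|\le\lambda$. Hence
\[
\tr(1-\Pi_t)\gamma+\tr\Pi_t(1-\gamma)\lesssim N(d(\gamma)+\hbar)^{1/2}.
\]
The left side is the trace norm of the diagonal blocks of $\gamma-\Pi_t$ with respect to $\Pi_t$. We bound the off-diagonal blocks by the Cauchy-Schwarz inequality, and obtain
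\[
N^{-1}\|\gamma-\Pi_t\|_{\tr}\lesssim(d(\gamma)+\hbar)^{1/4}.
\]
The projection $\omega_{N,t}$ minimizes $\tr\Op(h_t)\gamma$ over $0\le\gamma\le1$, and its rank is at most $\|\Op(h_t-1)\|_{\tr}\lesssim N$. Applying \eqref{eq:wan} to $h-1$, we get $d(\omega_{N,t})\lesssim\hbar^{1/2}$. Similarly, $d(\gamma_{N,t})\le\E_t\cH+C\hbar^{1/2}$. It follows that
\begin{equation}\label{eq:red}
N^{-1}\|\gamma_{N,t}-\omega_{N,t}\|_{\tr}\lesssim(\E_t\cH+\hbar^{1/2})^{1/4},\qquad \E_0\int|u|\lesssim\eps_N+\hbar^{1/8}.
\end{equation}
It remains to prove that $\E_t\cH\lesssim\eps_N+\hbar^c$. We write $\delta E=E_{K_2}[u]$, and note that $E_{K_2}[F]=E[f]+\delta E+O(K_2^{-1})$ uniformly.

Let $b$ be a fixed smooth symbol with $\nabla_pb=0$ for $|p|\ge2P$. The function $j=\int\nabla_pb\,u\,dp$ is bounded, and $\|j\|_2^2+\|j\|_3^3\lesssim\cH$ by \eqref{eq:coer}. Hence \eqref{eq:E01} gives
\begin{equation}\label{eq:bil}
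\Big|\int\delta E\cdot\nabla_pb\;u\Big|\lesssim\cY+\cH .
\end{equation}

\emph{Step 2: Excitations across the Fermi surface.} Since $u\le0$ on $\{h<0\}$ and $u\ge0$ elsewhere,
\[
\mathcal S(t):=\E_t\int|h||u|=\E_t\int hu .
\]
The quantities $\int hf$ and $\E_t\int F$ are conserved. We apply Proposition \ref{prp:vl} to $h-1$ and use the transport equation for $h$. Since $\int f\nabla_ph\,dp=\int\nabla_p\min(h,0)\,dp=0$, we obtain
\begin{equation}\label{eq:S}
\mathcal S(t)=\mathcal S(0)+\int_0^t\E_{t'}\int\delta E\cdot\nabla_ph\;u\;dt'+O(\hbar^c).
\end{equation}

\emph{Step 3: Kinetic energy at large momenta.} Let $V^\flat$ be the part of the integral \eqref{eq:V} with $\lambda\ge\hbar^2$. It is positive definite, and
\[
V^\flat(0)\lesssim\hbar^{-s},\qquad V-V^\flat\ge-C\hbar^{3-s},\qquad \|V-V^\flat\|_1\lesssim\hbar^{3-s}.
\]
We expand the nonnegative $V^\flat$-energy of the measure $N^{-1}\sum_i\delta_{x_i}-\rho_f$. This gives
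\[
N^{-2}\sum_{i<j}V(x_i-x_j)\ge\mu(\Phi)-\tfrac12\int\Phi\rho_f-C\hbar^{3-s}.
\]
Let $e(p)=\chi(p/P)|p|^2/2$, which equals $|p|^2/2$ on the support of $f$. Conservation of the many body energy and of $\mathcal E(f)$ now implies
\[
\E_t\int\big(\tfrac12|p|^2-e\big)F\le\mathcal T(t)+\eps_N+C\hbar^c,\qquad \mathcal T(t):=-\E_t\int(e+\Phi)u .
\]
Since $h=1$ for $|p|\ge P$, we conclude that
\begin{equation}\label{eq:HST}
\E_t\cH\lesssim\mathcal S(t)+\mathcal T(t)_++\eps_N+\hbar^c .
\end{equation}
By Proposition \ref{prp:vl}, $\mathcal T(0)-\mathcal T(t)$ equals, up to $O(\hbar^c)$, the time integral of the expectation of
\[
\int\partial_t\Phi\,\rho_u+\int\delta E\cdot p\,f+\int(p-\nabla e)\cdot\nabla\Phi\;u+\int\delta E\cdot\nabla e\;u .
\]
The continuity equation for $\rho_f$ gives $\int\delta E\cdot p\,f=-\int\partial_t\Phi\,\rho_u+O(K_2^{-1})$, so the first two terms cancel. The third term is supported in $\{|p|\ge P\}$ and is $O(\cH)$. The last one is bounded by \eqref{eq:bil}.

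\emph{Step 4: Conclusion.} By \eqref{eq:red}, $\mathcal S(0)+|\mathcal T(0)|\lesssim\eps_N+\hbar^c$. Combining this with \eqref{eq:bil}, \eqref{eq:S}, \eqref{eq:HST} and the last computation, we find
\[
\E_t\cH\lesssim\eps_N+\hbar^c+\int_0^t\E_{t'}(\cY+\cH)\,dt' .
\]
We apply Proposition \ref{prp:reg} with $\eta$ small, and then Gronwall's lemma. This gives $\E_t\cH\lesssim\eps_N+\hbar^c$, and \eqref{eq:main} follows from \eqref{eq:red}.
\end{proof}

\section{Regularity of the density}\label{sec:reg}

In this section we prove Proposition \ref{prp:reg}. The usual averaging lemmas use the $L^2$-norm of $u$, which is not controlled by $\cH^{1/2}$. We start with a substitute.

Let $k$ be large and $1\le R\le k^{1/1000}$. Let $\beta=\beta_R$, or $\beta=\beta_0$ with $R=1$. We set
\[
M=k^{1/10},\qquad\theta=M/k,\qquad r_\tau(x)=m_k*\int\beta(p)\,u(x-\tau p,p)\,dp,\qquad Z_\tau=\|r_\tau\|_2^2,
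\]
for $0\le\tau\le\theta$. For a vector field $w$ on $\T$, we write $\psi_\tau[w](x,p)=-\beta(p)(m_k*w)(x+\tau p)$, where the convolution includes the scalar product. Since $m_k$ is odd, $\int w\cdot r_\tau=\int u\,\psi_\tau[w]$.

\begin{lem}\label{lm:va}
For $0\le\tau\le\theta$ we have $\|r_\tau\|_\infty\lesssim R^3$, and
\begin{gather}
\int|u|\big(|\psi_\tau[w]|+M^{-1}|\nabla_p\psi_\tau[w]|\big)\lesssim(MR^3\cH)^{1/2}\|w\|_2,\qquad Z_\tau\lesssim MR^3\cH,\label{eq:va1}\\
\overline Z:=\theta^{-1}\int_0^\theta Z_\tau\,d\tau\lesssim R^3M^{-1/3}\cH .\label{eq:va2}
\end{gather}
\end{lem}

\begin{proof}
The bound on $\|r_\tau\|_\infty$ is clear from $|u|\le1$. Let $W=|h|+1/M$. Since $h$ is Lipschitz, $W$ varies by a bounded factor over distances of order $1/M$. For a momentum cube $\cC$ of side $1/M$ and any $p_0\in\cC$, we claim that
\[
\Big(\int_\cC|u|\,dp\Big)^2\lesssim\frac{M^{-3}}{W(x,p_0)}\int_\cC|h||u|\,dp .
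\]
If $|h(x,p_0)|\ge C/M$, then $|h|\simeq W$ on $\cC$, and the claim follows from $|u|\le1$. Otherwise $|\cC\cap\{|h|\le\lambda\}|\lesssim\lambda M^{-2}$, and we argue as for \eqref{eq:coer}. Using the Sobolev embedding on each cube, we deduce that, for any function $\psi$,
\begin{equation}\label{eq:pair}
\int|u||\psi|\lesssim\cH^{1/2}\Big(\sum_{|j|\le2}\int\frac{|M^{-|j|}\partial_p^j\psi|^2}{W}\,dxdp\Big)^{1/2}.
\end{equation}
Since $\tau/M\le1/k$, applying $M^{-1}\nabla_p$ to $\psi_\tau[w]$ gives bounded multiples of functions of the same form. In these, $m_k$ may be replaced by $k^{-1}\nabla m_k$, which obeys the same bounds. Now \eqref{eq:pair} and $W\ge1/M$ give \eqref{eq:va1}.

To prove \eqref{eq:va2}, we use duality with a family $w_\tau$ of norm one in $L^2(dx\,d\tau/\theta)$. By \eqref{eq:pair} and the preceding observation, it is enough to show that
\begin{equation}\label{eq:dual}
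\int_{|p|\le4RP}\Big|\theta^{-1}\int_0^\theta(m_k*w_\tau)(x+\tau p)\,d\tau\Big|^2\frac{dxdp}{W(x,p)}\lesssim R^3M^{-1/3}.
\end{equation}
Assumption (c) implies a bound on slabs. For every $x$, every unit vector $\kappa$ and every $\lambda\in\R$,
\begin{equation}\label{eq:slab}
\int_{|p|\le4RP,\ |\kappa\cdot p-\lambda|\le C/M}\frac{dp}{W(x,p)}\lesssim R^2M^{-1/3}.
\end{equation}
Indeed, at every point of a level surface of $h(x,\cdot)$ close to the Fermi surface, the function $\kappa\cdot p$ has a nonzero first or second derivative along the surface. By compactness, the slab cuts out an area $\lesssim M^{-1/2}$ from each such surface. By the coarea formula, these surfaces contribute $\lesssim M^{-1/2}\log M$. The remaining region, where $W\gtrsim1$, contributes $\lesssim R^2/M$.

We partition $\T$ into cubes $I$ of side comparable to $1/M$. On $I$, we may replace $W(x,p)$ with its value at a fixed point $x_I\in I$. Since $\theta R+1/k\ll1/M$, we may also replace $w_\tau$ with $w^I_\tau=\mathbf 1_{3I}w_\tau$. By \eqref{eq:Vk}, the total error in \eqref{eq:dual} is $\lesssim R^3M(k/M)^{-20}$. By Plancherel's identity in $x$, the contribution of $I$ is then at most a constant times
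\[
\sum_{k/2\le|q|\le2k}\int_{|p|\le4RP}\frac{|G_q(\theta q\cdot p)|^2}{W(x_I,p)}\,dp,\qquad
G_q(\lambda)=\int_0^1\widehat{w^I_{\theta v}}(q)\,e^{iv\lambda}\,dv .
\]
The Sobolev embedding and Plancherel's identity in $\lambda$ give
\[
\sum_{j\in\Z}\sup_{[j,j+1]}|G_q|^2\lesssim\int_0^1|\widehat{w^I_{\theta v}}(q)|^2dv .
\]
Each set $\{p:\theta q\cdot p\in[j,j+1]\}$ is a slab of width $\lesssim1/M$. We apply \eqref{eq:slab} and sum over $j$, $q$ and $I$. This proves \eqref{eq:dual}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:reg}]
Let $K_0$ be a large constant.

\emph{Step 1: Small frequencies and large momenta.} We have $\|\rho^0\|_2^2\lesssim\cH$ by \eqref{eq:coer}. For $R\ge1$ we have $\|\rho^R\|_1\lesssim R^{-2}\cH$ and $\|\rho^R\|_\infty\lesssim R^3$, so that $\|\rho^R\|_{3/2}^{3/2}\lesssim R^{-1/2}\cH$. The terms of \eqref{eq:Y} with $k\le K_0$ therefore contribute $\lesssim K_0^{3\alpha}\cH$. The terms with $R>k^{1/1000}$ contribute $\lesssim\cH$, since $3\alpha<1/4000$. In the remaining terms we have $\|m_k*\rho^0\|_2^2=Z_0$ for $\beta=\beta_0$, while for $\beta=\beta_R$ interpolation gives
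\begin{equation}\label{eq:int}
\|m_k*\rho^R\|_{3/2}^{3/2}\lesssim\cH^{1/2}Z_0^{1/2}\le k^{-1/60}\cH+k^{1/60}Z_0 .
\end{equation}

\emph{Step 2: The corrector.} Let $B=\int_0^\theta(1-\tau/\theta)Z_\tau\,d\tau$. We have
\[
Z_\tau=\sum_q|\widehat m_k(q)|^2\Big|\int e^{-iq\cdot(x+\tau p)}\beta(p)(F-f)\Big|^2 .
\]
Thus $B$ is a superposition of polynomials of degree at most two in $F$, whose total weight and symbol sizes are $\lesssim k^C$. Free transport acts on $Z_\tau$ as $\partial_\tau$. Using the Vlasov equation for $f$, we obtain
\begin{equation}\label{eq:dB}
(\partial_t+\cD_K)B=\overline Z-Z_0+2\int_0^\theta(1-\tau/\theta)\,I_\tau\,d\tau+O(k^CK^{-1}),
\end{equation}
where
\[
I_\tau=\int\big(E[f]\,u+E_K[u]\,F\big)\cdot\nabla_p\psi_\tau[r_\tau].
\]
We apply Proposition \ref{prp:vl} to $B$, with $K=K_2$ if $k\le K_1$ and with $K=K_3$ if $K_1<k\le K_2$. In both cases $k\le K^\sigma$.

Consider the errors in \eqref{eq:approx} and \eqref{eq:dB}, multiplied by the weights in \eqref{eq:Y} and \eqref{eq:int} and summed over $k$ and $R$. For each of the two values of $K$, they are at most a constant times
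\[
K^{\sigma C_*}\big(\hbar^{-3\alpha}K^{-c_0}+K^{C_*}\hbar^{c_0}\big).
\]
Here $C_*\ge1$ is an absolute constant, independent of $\alpha$ and $\sigma$, which we take at least as large as the exponent of $K$ in \eqref{eq:approx}. We choose $\sigma=c_0/(2C_*+1)$. By \eqref{eq:par}, the errors are then $\lesssim K_1^{-1/2}$. We omit them from the next two steps.

\emph{Step 3: The frequencies $K_0<k\le K_1$.} Here $K=K_2$. The first term of $I_\tau$ is $\lesssim M^2R^3\cH$ by \eqref{eq:va1}. For the second we use $0\le F\le1$, \eqref{eq:E01}, and the bound $\|r_\tau\|_3^3\lesssim R^3Z_\tau$. This gives
\[
|I_\tau|\lesssim M^2R^3\cH+MR^3\big(\|E^0\|_2\|r_\tau\|_2+\|E^1\|_{3/2}\|r_\tau\|_3\big)\lesssim M^2R^6(\cH+\cY).
\]
Moreover $0\le B\lesssim\theta MR^3\cH$, and $\theta M^2\le M^{-1/3}=k^{-1/30}$. Integrating \eqref{eq:dB} and using \eqref{eq:va2}, we find
\begin{equation}\label{eq:low}
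\int_0^t\E_{t'}Z_0\,dt'\lesssim R^6k^{-1/30}\Big(\int_0^t\E_{t'}(\cH+\cY)\,dt'+\E_0\cH+\E_t\cH\Big).
\end{equation}

\emph{Step 4: The frequencies $K_1<k\le K_2$.} Here $K=K_3$, and $\cY$ no longer controls the field. We use instead $\|E_{K_3}[u]\|_1\lesssim K_3^\alpha$ and $\|\nabla_p\psi_\tau[r_\tau]\|_\infty\lesssim MR^3$, which give $|I_\tau|\lesssim MR^6K_3^\alpha$. Since $\E_t\cH\lesssim1$, we obtain
\begin{equation}\label{eq:mid}
\int_0^t\E_{t'}Z_0\,dt'\lesssim R^6k^{-1/30}K_3^\alpha .
\end{equation}

\emph{Step 5: Summation.} For $R\le k^{1/1000}$ and $\alpha\le10^{-5}$, we have
\[
k^{3\alpha}\,R^{1/4}\,k^{1/60}\,R^6k^{-1/30}\le k^{-1/100-c}.
\]
We insert \eqref{eq:int}, \eqref{eq:low} and \eqref{eq:mid} in \eqref{eq:Y}, and sum over dyadic $k$ and $R$. Since $K_3^\alpha\le K_1^{1/200}$, the result is
\[
\int_0^t\E_{t'}\cY\,dt'\lesssim K_0^{3\alpha}\int_0^t\E_{t'}\cH\,dt'+K_0^{-1/100}\Big(\int_0^t\E_{t'}\cY\,dt'+\E_0\cH+\E_t\cH\Big)+K_1^{-1/200}.
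\]
The left side is finite, because $\cY\lesssim K_2^{3\alpha}\cH$. Choosing $K_0$ large, depending on $\eta$, we absorb the term containing $\cY$ on the right. This proves the proposition.
\end{proof}

\end{document}
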